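\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Absolute continuity of the center foliation and rigidity in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the conservative partially hyperbolic diffeomorphisms of closed 3-manifolds whose center foliation is absolutely continuous. Up to finite covers and iterates they are the time-one maps of smooth Anosov flows, the rotation extensions of Anosov maps of the 2-torus, and the derived from Anosov maps of the 3-torus that satisfy two explicit conditions on their Lyapunov exponents. We assume neither a homotopy class, nor dynamical coherence, nor ergodicity, nor any bound on the densities. In the third case we compute the polynomial growth rate of the conditional measures along center leaves, and show that it equals one exactly when the map is $C^\infty$ conjugate to its linearization. As a consequence, Var\~ao's rigidity theorem for uniformly bounded densities extends to all 3-manifolds, and on the 3-torus its hypothesis can be weakened to a sharp one.
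\end{abstract}

\section{Introduction}

A recurring theme in smooth dynamics is that an invariant structure which is usually irregular can be regular only for a short list of models. Partially hyperbolic diffeomorphisms are a natural place to test this principle. Their stable and unstable foliations are always absolutely continuous: volume disintegrates along the leaves into measures equivalent to length. Their center foliation often fails to be so, as Shub and Wilkinson showed \cite{SW}. One would like to know all the systems for which it does not fail.

In dimension three there are answers for particular classes of maps. Avila, Viana and Wilkinson \cite{AVW1} proved that a conservative perturbation of the time-one map of the geodesic flow of a negatively curved surface, if its center foliation is absolutely continuous, is again the time-one map of a smooth flow. In \cite{AVW2} they obtained rigidity for maps which fiber with compact center leaves and for maps which fix every center leaf. Both properties are hypotheses there. There are conservative examples, such as those of Bonatti, Gogolev and Potrie \cite{BGP}, which have neither.

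Derived from Anosov diffeomorphisms, that is, partially hyperbolic maps of $\T^3$ homotopic to a linear Anosov automorphism $A$, behave differently. For Anosov maps close to $A$, Gogolev \cite{Go} characterized absolute continuity of the center foliation by the periodic data of one strong bundle, and this condition does not give a smooth conjugacy (see also \cite{V1}). Var\~ao \cite{V2} proved that a conservative derived from Anosov map is $C^\infty$ conjugate to $A$ if and only if its center foliation has the Uniform Bounded Density (UBD) property of Micena and Tahzibi \cite{MT}. This property asks for two-sided bounds on the conditional densities which do not depend on the length of the plaques. Another proof is in \cite{MT2}, and rigidity from the Lyapunov exponents of volume is due to Saghin and Yang \cite{SY}.

Here we remove both the homotopy assumption and the uniformity assumption from Var\~ao's theorem. All maps are $C^\infty$, and partial hyperbolicity is meant in the pointwise sense. We write $\chi^s,\chi^c,\chi^u$ for the integrated Lyapunov exponents of volume, and $\chi^s_A,\chi^c_A,\chi^u_A$ for those of $A$. Our main result is the following.

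\begin{thm}\label{main}
Let $f$ be a conservative partially hyperbolic diffeomorphism of a closed connected 3-manifold $M$, and let $\F^c$ be an invariant foliation tangent to the center bundle. Then $\F^c$ is absolutely continuous if and only if, after passing to a finite cover and to a positive or negative iterate, one of the following holds.
\begin{itemize}
\item[(a)] $f$ is the time-one map of a $C^\infty$ volume preserving Anosov flow.
\item[(b)] $f$ commutes with a free $C^\infty$ volume preserving circle action tangent to the center bundle, and induces an area preserving Anosov diffeomorphism of the quotient $\T^2$.
\item[(c)] $M=\T^3$, $f$ is homotopic to a linear Anosov automorphism $A$ with $\chi^c_A>0$, and
$$\chi^c>0,\qquad \chi^u=\chi^u_A.$$
\end{itemize}
\end{thm}

For example, no conservative partially hyperbolic map in the homotopy classes of \cite{BGP} has an absolutely continuous center foliation.

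The next theorem measures how far a map in case (c) is from being linear. Let $\mu_x$ be the leafwise measure of volume on the center leaf of $x$, parametrized by arc length from $x$ (see \S\ref{prelim}).

\begin{thm}\label{growth}
Let $f$ be a conservative derived from Anosov diffeomorphism of $\T^3$ with absolutely continuous center foliation. For almost every $x$,
\begin{equation}\label{rate}
\lim_{R\to\infty}\frac{\log\mu_x([-R,R])}{\log R}=\frac{\chi^c}{\chi^c_A}\in(0,1].
\end{equation}
The limit equals $1$ if and only if $f$ is $C^\infty$ conjugate to its linearization. Values smaller than $1$ and arbitrarily close to $1$ occur.
\end{thm}

So the UBD property in \cite{V2} can be replaced by absolute continuity together with an upper bound $R^{o(1)}$ for the conditional density, relative to normalized length, on the center arc of radius $R$. The bound is needed only along some sequence of radii and on a set of points of positive volume. No bound of the form $R^{\eps}$ with a fixed $\eps>0$ would be enough.

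\begin{cor}\label{ubd}
In the setting of Theorem \ref{main}, $\F^c$ has the UBD property if and only if, up to a finite cover and an iterate, $f$ is as in (a), or as in (b), or is $C^\infty$ conjugate to a linear Anosov automorphism of $\T^3$.
\end{cor}

The main step is to show that absolute continuity makes the center holonomy affine between the leaves of at least one strong foliation. This is an invariance principle in the spirit of Ledrappier \cite{Le2} and of \cite{AVW1,TY,CP}. The versions in \cite{AVW1,TY,CP} require compact center leaves or bounded growth of center arcs. We do not have such control, and we use recurrence in its place. The affine structure gives unique integrability of the center bundle. We then apply the topological classification of Hammerlindl and Potrie \cite{HP,HP2} and, when $\pi_1(M)$ has exponential growth, that of Fenley and Potrie \cite{FP}. The latter is at present a preprint; Theorem \ref{growth} does not depend on it.

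\medskip
\textit{Structure of the paper:} Section \ref{prelim} fixes notation and states the results we quote. Section \ref{proof1} proves Theorem \ref{main}, except for the criterion in (c). That criterion, Theorem \ref{growth} and Corollary \ref{ubd} are proved in Section \ref{proof2}.

\section{Preliminaries}\label{prelim}

\begin{defn}
A diffeomorphism $f$ of a closed 3-manifold $M$ is \emph{partially hyperbolic} if it preserves a continuous splitting $TM=E^s\oplus E^c\oplus E^u$ into line bundles and, for some Riemannian metric, the functions $J^\sigma(x)=\|Df|E^\sigma_x\|$ satisfy $J^s<J^c<J^u$ and $J^s<1<J^u$ at every point. It is \emph{conservative} if it preserves a smooth volume $m$, which we normalize to be a probability.
\end{defn}

The functions $J^\sigma$ are H\"older. We write $J^\sigma_n(x)=\|Df^n|E^\sigma_x\|$ for $n\in\Z$, $\chi^\sigma(x)$ for the Lyapunov exponent at $x$, and $\chi^\sigma=\int\log J^\sigma\,dm$. We fix $\vartheta<1$ with $J^s\le\vartheta$ and $J^u\ge\vartheta^{-1}$. Passing to a finite cover and an iterate does not affect absolute continuity, so we assume that the three bundles are oriented and that $f$ preserves their orientations.

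The strong foliations $\F^s$ and $\F^u$ have uniformly $C^\infty$ leaves and absolutely continuous holonomies. The conditional measures of $m$ on unstable plaques are proportional to the measures $m^u_x$ whose density with respect to length is
$$y\mapsto\prod_{n\ge1}\frac{J^u(f^{-n}x)}{J^u(f^{-n}y)} .$$
Let $U_x:\R\to\F^u(x)$ be the oriented parametrization with $U_x(0)=x$ which sends Lebesgue measure to $m^u_x$. It is $C^\infty$, depends continuously on $x$ in the $C^\infty$ topology on compact sets, and satisfies $f(U_x(v))=U_{fx}(J^u(x)v)$. Two such parametrizations of the same leaf differ by an affine map. The word \emph{affine} will always refer to them, or to their stable analogues $S_x$.

We use the following from Pesin theory \cite{BP}. For almost every $x$ with $\chi^c(x)>0$, the points exponentially backward asymptotic to $x$ form an immersed surface, the Pesin unstable manifold. The conditional measures of $m$ on these surfaces are equivalent to area, and a set of full volume has full area in almost every one of them.

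A \emph{center foliation} $\F^c$ is an invariant continuous foliation whose leaves are $C^1$ and tangent to $E^c$. Let $e^c$ be the positive unit vector field in $E^c$ and $\phi_t$ the unit speed flow along $\F^c$. Define $\tau_n$ by
$$f^n(\phi_tx)=\phi_{\tau_n(x,t)}(f^nx).$$

The local stable saturation of a short center arc is a $C^1$ surface tangent to $E^s\oplus E^c$, and likewise for the unstable saturation \cite{BI}. Hence there are $\eps_0>0$ and $C_0>1$ such that any two points $p,q$ with $d(p,q)<\eps_0/C_0$ are joined by a unique path made of an unstable, a stable and a center arc, in this order, each of length less than $\eps_0$. We call it the \emph{connection} from $p$ to $q$. It depends continuously on $(p,q)$, and its legs have length at most $C_0d(p,q)$. Connections show that a function with continuous derivatives along the three foliations is $C^1$. The same holds for two transverse foliations of a $C^1$ surface.

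The conditional measures of $m$ on overlapping center plaques agree up to constants. For almost every $x$ they therefore define, through $t\mapsto\phi_tx$, a Radon measure $\mu_x$ on $\R$, unique up to a constant factor (see \cite{AVW1,EL}).

\begin{defn}
The foliation $\F^c$ is \emph{absolutely continuous} if $\mu_x$ is equivalent to Lebesgue measure for almost every $x$. It has the \emph{UBD property} if there is $K$ such that in every foliated box, however long, the conditional measures have densities in $[K^{-1},K]$ with respect to normalized length.
\end{defn}

When $\mu_x$ has a finite positive density at $0$, we normalize this density to be $1$. In the absolutely continuous case this applies to almost every $x$. Let $\Phi_x(t)$ be the signed $\mu_x$-measure of the interval from $0$ to $t$, and put $\Psi_x(t)=\Phi_x(t)/t$, $\Psi_x(0)=1$. Uniqueness of disintegration and the normalization give, almost everywhere,
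\begin{equation}\label{scale}
\Phi_{f^nx}(\tau_n(x,t))=J^c_n(x)\,\Phi_x(t)\qquad(n\in\Z,\ t\in\R).
\end{equation}

We now state the other results that we quote.

\begin{thm}[Atkinson \cite{At}]\label{atk}
Let $T$ be an ergodic automorphism of a probability space, $\varphi$ an integrable function with zero mean, $B$ a measurable set and $\eta>0$. For almost every $x\in B$ there are infinitely many $n>0$ with $T^nx\in B$ and $|\sum_{j<n}\varphi(T^jx)|<\eta$.
\end{thm}

\begin{thm}[Journ\'e \cite{Jo}]\label{journe}
Consider two transverse continuous foliations of complementary dimensions with uniformly $C^\infty$ leaves. A function which is uniformly $C^\infty$ along both is $C^\infty$, with bounds depending only on these data.
\end{thm}

\begin{thm}[\cite{HP,HP2,FP}]\label{class}
Let $f$ be a conservative partially hyperbolic diffeomorphism of a closed 3-manifold. After passing to a finite cover and an iterate, one of the following holds.
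\begin{itemize}
\item[(T)] $M=\T^3$ and $f$ is derived from Anosov.
\item[(N)] $E^c$ is tangent to the fibers of a continuous circle bundle over $\T^2$.
\item[(E)] $f$ is a strong collapsed Anosov flow in the sense of \cite[Definition 2.10]{BFP}.
\end{itemize}
\end{thm}

Case (E) is the strong form of \cite[Theorem A]{FP}, and it holds when $\pi_1(M)$ has exponential growth. We need only the following part of it. There are a topological Anosov flow on $M$ and a continuous map $h:M\to M$ homotopic to the identity which sends orbits, with nonzero speed, to curves tangent to $E^c$. The lift of $h$ to the universal cover sends each weak unstable leaf onto a properly embedded $C^1$ plane tangent to $E^c\oplus E^u$, and each weak stable leaf onto such a plane tangent to $E^s\oplus E^c$. In this case we orient $E^c$ by means of $h$.

Finally, let $f$ be a conservative derived from Anosov map, with lift $F$ to $\R^3$ and linearization $A$. The eigenvalues of $A$ are real with distinct moduli. Replacing $f$ by $f^{\pm2}$, we assume they are $0<\lambda_s<1<\lambda_c<\lambda_u$.

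\begin{thm}[\cite{Po,HP}; see {\cite[\S2]{GS}}]\label{DA}
There are invariant foliations $\F^{cs}$ and $\F^{cu}$ tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. They intersect in a center foliation whose lifted leaves are quasi-isometrically embedded lines. There is a continuous map $H=(H^s,H^c,H^u):\R^3\to\R^3$, written in the eigenbasis of $A$, such that $H-\mathrm{id}$ is $\Z^3$-periodic and $H\circ F=A\circ H$. The lifted leaves of $\F^{cs}$ and $\F^{cu}$ are the level sets of $H^u$ and $H^s$ respectively. For $\sigma=s,u$, the function $H^\sigma$ maps each lifted leaf of $\F^\sigma$ homeomorphically onto $\R$. Moreover, $f$ is ergodic \cite{GS}.
\end{thm}

\begin{thm}[\cite{DG}, see also \cite{KSW}]\label{periodic}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of $\T^3$ with linearization $A$. If $D_pf^n$ is conjugate to $A^n$ whenever $f^np=p$, then every conjugacy between $f$ and $A$ is a $C^\infty$ diffeomorphism.
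\end{thm}

\section{The proof of Theorem \ref{main}}\label{proof1}

In cases (a) and (b) the center leaves are the orbits of a smooth volume preserving flow, and $\mu_x$ is given by the time parameter. So $\F^c$ is absolutely continuous, and even has the UBD property. That (c) implies absolute continuity is part of Lemma \ref{criterion} below.

For the rest of this section we assume that $\F^c$ is absolutely continuous. The first lemma is our substitute for compactness of the center leaves.

\begin{lem}\label{return}
Let $Z$ be a measurable set on which $\chi^c(x)\ge0$. For almost every $x\in Z$ there are $n_k\to\infty$ such that the points $x_k=f^{-n_k}x$ belong to $Z$, $x_k\to x$, $\Psi_{x_k}\to\Psi_x$ locally uniformly, and
$$\tau_{-n_k}(x,t)\to\kappa t\qquad\text{for every }t\in\R.$$
Here $\kappa=0$ if $\chi^c(x)>0$, and $\kappa=1$ if $\chi^c(x)=0$.
\end{lem}

\begin{proof}
The map $x\mapsto(x,\Psi_x)$ is measurable, with values in the separable metric space $M\times C(\R)$. Partition $Z$ into countably many sets whose images have diameter less than $1/k$. Almost every $x$ returns to its own set at some time $-n_k<-k$ with $|J^c_{-n_k}(x)-\kappa|<1/k$. This follows from Poincar\'e recurrence if $\chi^c(x)>0$, and from Theorem \ref{atk}, applied to the ergodic components, if $\chi^c(x)=0$. By \eqref{scale},
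$$\Phi_{x_k}(\tau_{-n_k}(x,t))\to\kappa\Phi_x(t)=\Phi_x(\kappa t).$$
The functions $\Phi_{x_k}$ are increasing and converge locally uniformly to the strictly increasing function $\Phi_x$. The conclusion follows.
\end{proof}

We shall use a standard consequence of the uniform continuity of $\log J^c$.
\begin{itemize}
\item[$(*)$] If $\limsup_{n\to\infty}\frac1n\log J^c_{-n}(y)<0$, then every short enough arc through $y$ tangent to $E^c$ shrinks exponentially under $f^{-n}$, and all its backward iterates are as short as we wish.
\end{itemize}

\begin{lem}\label{constant}
The function $\chi^c(x)$ is almost everywhere equal to $\chi^c$. If $\chi^c>0$, then for almost every $x$ the set $\bigcup_t\F^u(\phi_tx)$ lies in the Pesin unstable manifold of $x$.
\end{lem}

\begin{proof}
Suppose that $P=\{x:\chi^c(x)>0\}$ has positive measure. Apply Lemma \ref{return} to the subsets of $P$ on which the length allowed by $(*)$ is bounded below. For almost every $x\in P$, every center arc through $x$ then shrinks exponentially in backward time. So $\bigcup_t\F^u(\phi_tx)$ lies in the Pesin unstable manifold of $x$.

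This set contains a $C^1$ disc of uniform size around $x$, transverse to $\F^s$. For almost every $x\in P$, almost every point of the disc has equal forward and backward center exponents, and their common value is $\chi^c(x)$. By absolute continuity of the stable holonomy, the center exponent equals $\chi^c(x)$ almost everywhere in a ball of uniform radius around $x$. Since $M$ is connected, it is almost everywhere constant.

The same argument applies to $f^{-1}$. In the remaining case the exponent vanishes almost everywhere.
\end{proof}

Replacing $f$ by $f^{-1}$ if necessary, we assume from now on that $\chi^c\ge0$. If $\chi^c=0$, every statement about $\F^u$ below has a counterpart for $\F^s$.

\begin{lem}\label{joint}
Let $\delta=\eps_0/(10C_0)$. For all $x\in M$, $y\in\F^u_\delta(x)$ and $|t|\le\delta$, the connection from $\phi_tx$ to $y$ has a trivial stable leg. Consequently $\F^c$ and $\F^u$ jointly integrate to an invariant foliation $\F^{cu}$ with $C^1$ leaves.
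\end{lem}

\begin{proof}
By continuity we may assume that $x$ is as in Lemma \ref{return}. For large $k$ and all $|t|\le\delta$, the points $f^{-n_k}\phi_tx$ and $f^{-n_k}y$ are within distance $3\delta$, so they have a connection. Its image under $f^{n_k}$ is a path $\gamma_t$ from $\phi_tx$ to $y$, which depends continuously on $t$.

Consider the set of $t$ for which $\gamma_t$ is the connection from $\phi_tx$ to $y$. It contains $0$ and is closed. It is also open, by uniqueness of connections, since the legs of this connection have length at most $\eps_0/5$. So it is all of $[-\delta,\delta]$. The stable leg therefore has length at most $\eps_0\vartheta^{n_k}$, and we let $k\to\infty$.

It follows that the local unstable saturations of center arcs are locally saturated by both foliations. Two of these $C^1$ surfaces thus coincide near any common point, and they are the plaques of $\F^{cu}$.
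\end{proof}

Let $g_{x,y}$ be the unstable holonomy between center leaves, written in arc length: $\phi_{g_{x,y}(t)}y\in\F^u_{\eps_0}(\phi_tx)$ and $g_{x,y}(0)=0$. For $y\in\F^u(x)$ put
$$\Delta^u(x,y)=\prod_{n\ge1}\frac{J^c(f^{-n}y)}{J^c(f^{-n}x)}.$$
The next lemma is the one-dimensional case of \cite[Theorem B]{PSW}. We give the proof because dynamical coherence is not yet available.

\begin{lem}\label{C1hol}
The map $g_{x,y}$ is $C^1$, and $g_{x,y}'(t)=\Delta^u(\phi_tx,\phi_{g_{x,y}(t)}y)$.
\end{lem}

\begin{proof}
Let $I$ be a center arc of length at most $\eps^{1/2}$, carried to a center arc $I'$ along unstable arcs of length at most $\eps$. We claim that $|I'|/|I|\to1$ uniformly as $\eps\to0$.

Put $\ell_j=|f^{-j}I|$, and let $\eps_j\le\vartheta^j\eps$ be the largest length of the $f^{-j}$-images of these unstable arcs. As long as $\eps_j>\eps^{1/2}\ell_j$, the set $f^{-j}(I\cup I')$ has diameter $O(\vartheta^j\eps^{1/2})$, and $\eps_j/\ell_j$ decreases geometrically because $J^c<J^u$. So there is a first $n\ge0$ with $\eps_n\le\eps^{1/2}\ell_n$. Since $J^c$ is H\"older,
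$$|I'|/|I|=(1+o(1))\,|f^{-n}I'|/|f^{-n}I|.$$
The arcs $f^{-n}I$ and $f^{-n}I'$ are short, hence almost straight, and their endpoints are $\eps^{1/2}\ell_n$-close. This proves the claim.

For a general holonomy, apply the claim to $f^{-N}I$, where $I$ shrinks to a point, and then let $N\to\infty$.
\end{proof}

\begin{lem}\label{invariance}
For almost every $x$ and almost every $y\in\F^u_\delta(x)$,
\begin{equation}\label{uinv}
\Phi_y(g_{x,y}(t))=\Delta^u(x,y)\,\Phi_x(t)\qquad(|t|\le\delta).
\end{equation}
\end{lem}

\begin{proof}
Take a compact set $K$ of almost full measure on which $z\mapsto\Psi_z$ is continuous. By Egorov's theorem there is $Z\subset K$, also of almost full measure, consisting of density points of $K$ along unstable leaves, with a uniform rate. Let $x\in Z$ and $n_k$ be as in Lemma \ref{return}.

The arcs $f^{-n_k}\F^u_\delta(x)$ contain $x_k\in Z$, and their lengths tend to zero. By bounded distortion, the proportion of points $y\in\F^u_\delta(x)$ with $y_k=f^{-n_k}y\in K$ tends to $1$. So for almost every $y$ we may pass to a subsequence along which $y_k\in K$. Then $y_k\to x$ and $\Psi_{y_k}\to\Psi_x$.

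Fix $0<|t|\le\delta$, and put $t'=g_{x,y}(t)$, $t_k=\tau_{-n_k}(x,t)$ and $t'_k=\tau_{-n_k}(y,t')$. We have $t_k\to\kappa t$, and $t'_k/t_k\to1$ by Lemma \ref{C1hol}. By \eqref{scale},
$$\frac{\Phi_y(t')}{\Phi_x(t)}=\frac{J^c_{-n_k}(x)}{J^c_{-n_k}(y)}\cdot\frac{t'_k\,\Psi_{y_k}(t'_k)}{t_k\,\Psi_{x_k}(t_k)}\longrightarrow\Delta^u(x,y).\qedhere$$
\end{proof}

We now exchange the roles of the two foliations, as in \cite{TY}. The advantage is that the unstable conditional measures are continuous, so the conclusion holds at every point.

\begin{lem}\label{affine}
There is a continuous additive cocycle $a^u:M\times\R\to\R$ over $\phi$ with the following property. For every $x\in M$, $v\in\R$ and $y=U_x(v)$, the holonomy $g_{x,y}$ is defined on all of $\R$, is a homeomorphism of $\R$, and satisfies
\begin{equation}\label{aff}
\phi_{g_{x,y}(t)}y=U_{\phi_tx}\big(e^{a^u(x,t)}v\big).
\end{equation}
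Moreover,
\begin{equation}\label{acob}
a^u(f^nx,\tau_n(x,t))=a^u(x,t)+\log J^u_n(\phi_tx)-\log J^u_n(x).
\end{equation}
\end{lem}

\begin{proof}
Take a small foliated box for $\F^{cu}$ whose plaques $Q$ are products $I^c\times I^u$ of a center arc and an unstable arc. Let $m_Q$ be the conditional measure of $m$. For almost every $Q$, the conditional measures of $m_Q$ on center and unstable arcs are the normalized restrictions of the measures $\mu_z$ and $m^u_z$.

Write $m_Q=\int\mu^b\,d\nu(b)$, where $b\in I^u$ and $\mu^b$ is a probability on $I^c$. By Lemma \ref{C1hol}, almost every $\mu^b$ is equivalent to length. Hence $m_Q$ is equivalent to the product of length with $\nu$, and its unstable conditional measures are equivalent to $\nu$. Lemma \ref{invariance} now says that $\mu^b$ is the same for $\nu$-almost every $b$. So $m_Q$ is a product measure, and almost every unstable conditional measure equals $\nu$. By continuity, the center holonomy between any two unstable arcs of any plaque preserves the normalized measures $m^u$. In other words, it is affine.

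By composition, the center holonomy along $\phi_{[0,t]}x$ has the form $U_x(v)\mapsto U_{\phi_tx}(e^{a^u(x,t)}v)$ near $x$. This defines the cocycle $a^u$. It is continuous, because for small $t$ the number $e^{a^u(x,t)}$ is the ratio of the $m^u$-lengths of an arc of fixed size and of its image.

Now let $v$ be arbitrary, and let $y(t)$ be the right side of \eqref{aff}. Given $t_0$, cover the unstable arc from $\phi_{t_0}x$ to $y(t_0)$ by finitely many product plaques. For $t$ near $t_0$, the center holonomy into $\F^u(\phi_tx)$ is defined on this whole arc. It is locally affine, hence affine, so it sends $y(t_0)$ to $y(t)$. Thus $y(t)$ moves monotonically along the center leaf of $y$, which defines $g_{x,y}$ on $\R$. Its inverse is $g_{y,x}$. Finally, \eqref{acob} follows by applying $f^n$ to \eqref{aff}.
\end{proof}

\begin{lem}\label{unique}
Every curve tangent to $E^c$ lies in a leaf of $\F^c$. If $\chi^c=0$, then $\F^c$ is a $C^1$ foliation.
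\end{lem}

\begin{proof}
On a plaque $Q$ of $\F^{cu}$, let $V(z)$ be the affine coordinate of the center projection of $z$ to a fixed unstable arc. The function $V$ is constant along center arcs. By Lemma \ref{affine} it has a continuous nonzero derivative along unstable arcs. So $V$ is a $C^1$ submersion, and a curve in $Q$ tangent to $E^c$ lies in a center plaque.

Suppose that $\chi^c>0$, and let $\sigma$ be an arc tangent to $E^c$ in a foliated box for $\F^{cu}$. If $\sigma$ were not contained in one plaque, it would meet an interval of plaques. By Lemma \ref{constant}, one of them, $Q$, would lie in the Pesin unstable manifold of a typical point. Then $(*)$ applies at every $y\in\sigma\cap Q$. For $z\in\sigma$ near $y$, all the backward iterates of $y$ and $z$ are close to each other, so $f^{-n}$ sends the connection from $y$ to $z$ to a connection for every $n\geq0$. Its stable leg must be trivial, and $z\in Q$. Thus $\sigma\cap Q$ is open and closed in $\sigma$, a contradiction.

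Suppose that $\chi^c=0$. Then we also have the foliation $\F^{cs}$ and a stable cocycle $a^s$. Let $\pi$ be the local projection along center plaques onto a smooth transversal $\Sigma$. If $\pi z=\phi_tz$, the derivative of $\pi$ at $z$ along $\F^u$ is multiplication by $e^{a^u(z,t)}$ from $E^u_z$ to $E^u_{\pi z}$, followed by the projection to $T\Sigma$ along $E^c$. It is continuous in $z$. The same is true along $\F^s$, and $\pi$ is constant along $\F^c$. So $\pi$ is a $C^1$ submersion, and it is constant on every curve tangent to $E^c$.
\end{proof}

We now apply Theorem \ref{class}. By Lemma \ref{unique}, the center curves which appear there are leaves of $\F^c$.

\begin{lem}\label{hyp}
In case (E) there are $c,C>0$ such that $a^u(x,t)\ge ct-C$ for all $x$ and all $t\ge0$. If $\chi^c=0$, then also $a^s(x,t)\le-ct+C$.
\end{lem}

\begin{proof}
We work in the universal cover, where $h$ is onto. Let $x=h(p)$. The image of the weak unstable leaf of $p$ is a properly embedded plane tangent to $E^c\oplus E^u$. As $E^c$ and $E^u$ are uniquely integrable, this plane is $\F^{cu}(x)$. So the weak unstable leaf of $p$ contains a point $q$ with $h(q)=y=U_x(1)$.

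The orbits of $p$ and $q$ are backward asymptotic inside their weak leaf, and $h$ is uniformly continuous. Hence there are times $t_j<0$ such that $\F^c(y)$ crosses the local unstable leaf of $\phi_{t_j}x$ at distance tending to zero from $\phi_{t_j}x$. In the plane $\F^{cu}(x)$, leaves of two transverse foliations meet at most once. So \eqref{aff} gives $e^{a^u(x,t_j)}\to0$.

In particular, every $x\in M$ has a time $t<0$ with $a^u(x,t)<-1$. By compactness these times can be chosen bounded, and the cocycle identity gives the estimate. The stable case is symmetric.
\end{proof}

\begin{lem}\label{zero}
In cases (N) and (E) we have $\chi^c=0$.
\end{lem}

\begin{proof}
In case (N), $\tau_n(x,1)$ is bounded. In case (E), Lemma \ref{hyp} and \eqref{acob} give
$$c\,\tau_n(x,1)-C\le a^u(f^nx,\tau_n(x,1))=O(n).$$
We conclude with Ma\~n\'e's argument (see \cite{SW}). For almost every $x$, absolute continuity implies that $\chi^c(\phi_tx)=\chi^c$ for almost every $t$. If $\chi^c>0$, then $\tau_n(x,1)=\int_0^1J^c_n(\phi_tx)\,dt$ grows exponentially, a contradiction.
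\end{proof}

In case (T), Lemma \ref{criterion} gives alternative (c). So we assume from now on that we are in case (N) or (E).

Since $\F^c$ is $C^1$, the conditional measures have continuous positive densities. Thus $\Phi_x$ is defined for every $x$, and $\rho(x,t)=\Phi_x'(t)$ is a continuous multiplicative cocycle over $\phi$. It is the Jacobian of $\phi_t$ with respect to $m$. By continuity, \eqref{scale} and \eqref{uinv} hold everywhere. A long holonomy is locally a composition of short ones, so \eqref{uinv} holds for all $y\in\F^u(x)$ and all $t\in\R$. The same is true for stable holonomies.

\begin{lem}\label{complete}
For every $x$ we have $\Phi_x(\R)=\R$. In particular, $\rho(x,T)=1$ whenever $\phi_Tx=x$.
\end{lem}

\begin{proof}
Let $\ell(x)=\Phi_x(+\infty)$. As $g_{x,y}$ is a homeomorphism of $\R$, we have $\ell(y)=\Delta^u(x,y)\ell(x)$ for $y\in\F^u(x)$, and similarly on stable leaves. Along center leaves,
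$$\ell(x)=\Phi_x(t)+\rho(x,t)\,\ell(\phi_tx).$$
If $\ell$ is finite at one point, connections therefore show that it is finite and continuous on $M$. Consider then the flow of the vector field $\ell e^c$. Along the leaf of $x$, the remaining mass $\xi=\ell(x)-\Phi_x(t)$ satisfies $\dot\xi=-\xi$. So the time-one map is a homeomorphism of $M$ which preserves every center leaf and multiplies the $\mu$-measure of every center arc by $e^{-1}$. It multiplies the volume of every set by $e^{-1}$, which is impossible.

The same argument applies at $-\infty$. If $\phi_Tx=x$ and $\rho(x,T)\ne1$, then one of $\Phi_x(\pm\infty)$ is the sum of a convergent geometric series. This proves the last assertion.
\end{proof}

\begin{lem}\label{field}
There is a continuous function $w:M\to(0,\infty)$ such that
\begin{equation}\label{w}
\rho(x,t)=\frac{w(\phi_tx)}{w(x)},\qquad J^c(x)=\frac{w(x)}{w(fx)}.
\end{equation}
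\end{lem}

\begin{proof}
In case (N), take $w(x)=1/\Phi_x(T(x))$, where $T(x)$ is the length of $\F^c(x)$. The first identity follows from $\rho(x,T(x))=1$, and the second from \eqref{scale}.

In case (E), Lemma \ref{hyp} shows that the center holonomy is uniformly hyperbolic. So $\phi$ is itself a topological Anosov flow, with weak foliations $\F^{cs}$ and $\F^{cu}$, and the closing lemma and the spectral decomposition apply to it. A wandering open set $W$ would satisfy
$$\int_W\int_\R\rho(x,t)\,dt\,dm(x)=\int_\R m(\phi_tW)\,dt<\infty,$$
contrary to Lemma \ref{complete}. Hence $\phi$ has a dense orbit, say that of $x_0$.

We follow Liv\v sic and put $w(\phi_tx_0)=\rho(x_0,t)$. To extend $w$ to a positive continuous function, it suffices to show that $\rho(z,T)\to1$ uniformly as $d(z,\phi_Tz)\to0$. For bounded $T$ this follows from Lemma \ref{complete} and compactness. For large $T$ we use the closing lemma. It provides a short stable holonomy followed by a short unstable holonomy which carry $\phi_{[0,T]}z$ to an arc of a closed leaf, and this arc differs from a whole number of periods by a short arc. Differentiating \eqref{uinv} gives
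$$\frac{\rho(y,g_{x,y}(t))}{\rho(x,t)}=\frac{\Delta^u(x,y)}{\Delta^u(\phi_tx,\phi_{g_{x,y}(t)}y)}.$$
The right side is close to $1$ when the holonomy is short at both ends, whatever the value of $t$. The same holds for stable holonomies. Since $\rho=1$ over each period of a closed leaf, $\rho(z,T)$ is close to $1$. This proves the first identity in \eqref{w}.

Differentiating \eqref{scale} gives $\rho(fx,\tau_1(x,t))J^c(\phi_tx)=J^c(x)\rho(x,t)$. Thus the continuous function $J^c\cdot(w\circ f)/w$ is $\phi$-invariant, and so it is constant. The integral of its logarithm is $\chi^c=0$, so the constant is $1$.
\end{proof}

By \eqref{w}, the vector field $X=e^c/w$ is $f$-invariant, and the time parameter of its flow $\psi_t$ is proportional to $\mu_x$ on each leaf. So $\psi_t$ commutes with $f$ and preserves $m$. The next step follows the scheme of \cite{AVW1}.

\begin{lem}\label{smooth}
The vector field $X$ is $C^\infty$.
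\end{lem}

\begin{proof}
The norms $J^c_n$, $n\in\Z$, are uniformly bounded above and below. So $f$ is $r$-normally hyperbolic for every $r$, and the leaves of $\F^c$, $\F^{cs}$ and $\F^{cu}$ are uniformly $C^\infty$ \cite{HPS}.

Consider $V$ and $\pi$ from the proof of Lemma \ref{unique}. The function $V$ is constant on center arcs and affine on unstable arcs. By Theorem \ref{journe} it is uniformly $C^\infty$ on the plaques $Q$ of $\F^{cu}$. Hence so is $\pi|_Q=(V|_{\Sigma\cap Q})^{-1}\circ V$. In the same way $\pi$ is uniformly $C^\infty$ along $\F^{cs}$, and thus along $\F^s$. By Theorem \ref{journe}, $\pi$ is $C^\infty$. Therefore $e^c$, $J^c$ and $\rho$ are $C^\infty$.

The first identity in \eqref{w} shows that $w$ is uniformly smooth along $\F^c$. The second gives $w(y)=w(x)/\Delta^u(x,y)$ for $y\in\F^u(x)$. Since $J^c$ is smooth and $f^{-1}$ contracts $\F^u$, the product $\Delta^u(x,y)$ converges with all its derivatives in $y$ along $\F^u(x)$. So $w$ is uniformly smooth along $\F^u$, and likewise along $\F^s$. Two applications of Theorem \ref{journe} show that $w$ is $C^\infty$.
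\end{proof}

In case (N), every orbit of $\psi$ has least period $1$. So $\psi$ is a free smooth circle action. The splitting $E^s\oplus E^u$ and the volume descend to the quotient torus, and we obtain (b).

In case (E), $\psi_t$ commutes with $f$, so it preserves $\F^s$ and $\F^u$. It acts on their leaves by center holonomy. By Lemma \ref{hyp} it is a smooth Anosov flow, and it is transitive. It remains to prove the following, for which compare \cite{BFP,BZ}.

\begin{lem}
In case (E), $f^N=\psi_T$ for some $N\ge1$ and $T\ne0$.
\end{lem}

\begin{proof}
The flow has finitely many periodic orbits of each period, and $f$ permutes them. So some map $G=\psi_{t_1}\circ f^{N_1}$, $N_1\geq1$, fixes a periodic point $p$ of the flow. Let $G'=\psi_{T_0}$, where $T_0$ is the period of $p$. Both maps preserve $m$ and $X$, and both are linear in the parametrizations $U_p$ and $S_p$. Their pairs of multipliers therefore have the form $(\alpha,\alpha^{-1})$ and $(\beta,\beta^{-1})$, with $\alpha>0$ and $\beta>1$.

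The orbit of $p$ has a homoclinic orbit. So for some $t_0$ the set
$$D=\{(v,v')\in\R^2:\ \psi_{t_0}(U_p(v))=S_p(v')\}$$
contains a point with $vv'\ne0$. This set is closed and discrete, because compact stable and unstable arcs meet in finitely many points. It is invariant under the diagonal maps $(\alpha,\alpha^{-1})$ and $(\beta,\beta^{-1})$. Hence $\alpha$ and $\beta$ generate a discrete subgroup of $(0,\infty)$, and $\alpha^i=\beta^j$ for some integers $i\ge1$ and $j$.

The map $G^iG'^{-j}$ is the identity on $\F^u(p)$ and commutes with the flow. So it is the identity on the weak unstable leaf of $p$, which is dense. Thus $f^{iN_1}=\psi_T$ for some $T$, and $T\neq0$ since $f$ is partially hyperbolic.
\end{proof}

Replacing $X$ by $TX$ gives (a). Together with Lemma \ref{criterion}, whose proof uses only Lemmas \ref{return}--\ref{unique}, this proves Theorem \ref{main}. \qed

\section{The proof of Theorem \ref{growth}}\label{proof2}

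In this section $f$ is a conservative derived from Anosov map, and we use the notation of Theorem \ref{DA}. In particular $\chi^c_A>0$. Lifted center leaves are quasi-isometrically embedded, $H^s$ and $H^u$ are constant on them, and $H-\mathrm{id}$ is bounded. So the length of a long center arc is comparable to the difference of the values of $H^c$ at its endpoints. Hence there are $L,C>0$ such that
\begin{equation}\label{stretch}
C^{-1}\lambda_c^n\le|\tau_n(x,\pm L)|\le C\lambda_c^n\qquad(x\in\T^3,\ n\ge0).
\end{equation}

The inequalities in the next lemma are due to Micena and Tahzibi \cite{MT}. The proof is Ledrappier's argument \cite{Le}, in the form used by Saghin and Yang \cite{SY}; see \cite{BSYY} for related recent results.

\begin{lem}\label{jensen}
We have $\chi^u\le\chi^u_A$ and $\chi^s\ge\chi^s_A$. For $\sigma=s,u$, the equality $\chi^\sigma=\chi^\sigma_A$ holds if and only if $H^\sigma$ is affine on every leaf of $\F^\sigma$. In that case $\log J^\sigma-\chi^\sigma_A$ is a continuous coboundary.
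\end{lem}

\begin{proof}
We treat $\sigma=u$. Let $\eta$ be the pullback of Lebesgue measure by $H^u$ on each unstable leaf. It is well defined on $\T^3$, and $\eta(fB)=\lambda_u\eta(B)$. Take an increasing generating measurable partition $\xi$ subordinate to $\F^u$, with bounded atoms \cite{Le}. Let $m_x$ and $\eta_x$ be the normalized restrictions of $m^u_x$ and $\eta$ to $\xi(x)$, and put $P_n(x)=(f^{-n}\xi)(x)$. Then
$$-\log\eta_x(P_n(x))=n\chi^u_A+\log\eta(\xi(x))-\log\eta(\xi(f^nx)).$$
The left side is nonnegative, so the coboundary on the right is integrable and has integral zero. The same computation gives $-\int\log m_x(P_n(x))\,dm=n\chi^u$. By Jensen's inequality,
$$n(\chi^u-\chi^u_A)=\int\log\frac{\eta_x(P_n(x))}{m_x(P_n(x))}\,dm\le\log\int\frac{\eta_x(P_n(x))}{m_x(P_n(x))}\,dm\le0.$$
If $\chi^u=\chi_A^u$, then $\eta_x(P_n(x))=m_x(P_n(x))$ almost everywhere for every $n$, and so $\eta_x=m_x$. Thus $H^u$ is affine near almost every point of its unstable leaf. By iteration and recurrence it is affine on almost every leaf, and by continuity on every leaf.

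Conversely, suppose that $H^u$ is affine on every leaf. Its slope in the parametrization $U_x$ has absolute value $e^{\varphi(x)}$, for a continuous function $\varphi$ on $\T^3$. The relation $H^u\circ F=\lambda_uH^u$ gives $\log J^u=\chi^u_A+\varphi-\varphi\circ f$.
\end{proof}

For Anosov maps close to $A$, the following criterion is equivalent to that of Gogolev \cite{Go}.

\begin{lem}\label{criterion}
A center foliation of $f$ is absolutely continuous if and only if $\chi^c>0$ and $\chi^u=\chi^u_A$.
\end{lem}

\begin{proof}
Suppose that $\F^c$ is absolutely continuous. By Lemma \ref{unique} it is the foliation of Theorem \ref{DA}. If $\chi^c\le0$, Lemma \ref{return} applied to $f^{-1}$ shows that $\tau_n(x,L)$ is bounded along a subsequence, contrary to \eqref{stretch}. So $\chi^c>0$, and Lemma \ref{affine} applies.

For $x\in\R^3$, consider the measure $H^u_*m^u_x$ on $\R$, up to a constant factor. It depends continuously on $x$ and is constant along unstable leaves. It is also constant along center leaves, because center holonomies are affine and preserve $H^u$. So it has the form $N(H^s(x))$, with $N$ continuous.

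For $k=(k^s,k^c,k^u)\in\Z^3$, the class $N(z+k^s)$ is the translate of $N(z)$ by $k^u$. The characteristic polynomial of $A$ is irreducible, so the pairs $(k^s,k^u)$ are dense in $\R^2$. Letting $k^s\to0$, we see that the class $N(z)$ is invariant under every translation. It is therefore the class of $e^{\beta(z)v}\,dv$ for some $\beta(z)\in\R$. The function $\beta$ is continuous and $\beta(z+k^s)=\beta(z)$, so it is constant. Applying $F$ gives $\beta=\beta/\lambda_u$, and hence $\beta=0$. Thus $H^u$ is affine on unstable leaves, and $\chi^u=\chi^u_A$ by Lemma \ref{jensen}.

Conversely, suppose that $\chi^c>0$ and $\chi^u=\chi^u_A$, and let $\F^c$ be the foliation of Theorem \ref{DA}. By Lemma \ref{jensen}, $H^u$ is a $C^1$ submersion on each plaque of $\F^{cu}$, and its level curves are the center plaques. By ergodicity almost every point has a two-dimensional Pesin unstable manifold. Its local pieces are open in plaques of $\F^{cu}$, by the argument with connections in Lemma \ref{unique}. The conditional measures of $m$ on these pieces are equivalent to area. By Fubini's theorem, for almost every $x$ the measure $\mu_x$ is equivalent to Lebesgue measure on some interval $(-r(x),r(x))$. We can then normalize $\mu_x$ at $0$, and \eqref{scale} holds.

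Choose $r_0,c_0>0$ such that $Z=\{z:\ r(z)>r_0,\ |\Phi_z(\pm r_0)|>c_0\}$ has positive measure. Almost every $x$ visits $Z$ at arbitrarily large negative times $-n$. For fixed $t$, we have $\Phi_{f^{-n}x}(\tau_{-n}(x,t))\to0$ by \eqref{scale}. So $|\tau_{-n}(x,\pm t)|<r_0$ at some such time, and $\mu_x$ is equivalent to Lebesgue measure on $[-t,t]$. This proves absolute continuity. By Lemma \ref{unique} there is no other center foliation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Choose $K$ such that $Z=\{z:\ K^{-1}\le\mu_z([-L,L])\le K\}$ has positive measure. For almost every $x$, the successive times $n_k$ with $f^{-n_k}x\in Z$ satisfy $n_{k+1}/n_k\to1$. The map $f^{n_k}$ sends the center arc of radius $L$ around $f^{-n_k}x$ to an arc around $x$. By \eqref{stretch}, both halves of this arc have length comparable to $e^{n_k\chi^c_A}$. By \eqref{scale}, its $\mu_x$-measure is $e^{n_k\chi^c+o(n_k)}$. Since $\mu_x([-R,R])$ is monotone in $R$, the limit in \eqref{rate} exists and equals $\chi^c/\chi^c_A$.

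The three exponents of $f$, like those of $A$, have sum zero. So Lemmas \ref{jensen} and \ref{criterion} give
$$0<\chi^c=-\chi^s-\chi^u_A\le-\chi^s_A-\chi^u_A=\chi^c_A.$$
(The upper bound is already in \cite{Mi}.) If equality holds, then $\chi^s=\chi^s_A$. By Lemma \ref{jensen}, both $\log J^s-\chi^s_A$ and $\log J^u-\chi^u_A$ are then continuous coboundaries. Since $f$ preserves volume, so is $\log J^c-\chi^c_A$. Hence $f$ is Anosov and has the periodic data of $A$, and by Theorem \ref{periodic} the conjugacy induced by $H$ is $C^\infty$. As $H$ is also the conjugacy for the original map, the passage to $f^{\pm2}$ is harmless. Conversely, a smooth conjugacy gives $\chi^c=\chi^c_A$.

For the last assertion we perturb $A$ inside its center stable planes, as in \cite{V1}. Let $(x^s,x^c,x^u)$ be eigencoordinates near $0\in\T^3$, and let $b$ be a bump function equal to $1$ near $0$. Let $G_\eps$ be the flow which preserves each plane $x^u=\mathrm{const}$ and is generated there by the Hamiltonian $x^sx^c\,b$. For small $\eps\ne0$, the map $f_\eps=G_\eps\circ A$ is conservative and derived from Anosov, and $f_\eps^*dx^u=\lambda_u\,dx^u$. So $\chi^u=\chi^u_A$. Moreover $\chi^c\to\chi^c_A$ as $\eps\to0$. By Lemma \ref{criterion} the center foliation of $f_\eps$ is absolutely continuous. The eigenvalues of $f_\eps$ at $0$ differ from those of $A$, so there is no smooth conjugacy. Thus the limit \eqref{rate} for $f_\eps$ is less than $1$, and it tends to $1$ as $\eps\to0$.
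\end{proof}

\begin{proof}[Proof of Corollary \ref{ubd}]
In each of the three models the center leaves are the orbits of a smooth nonsingular volume preserving flow, so the UBD property holds. Conversely, the UBD property implies absolute continuity, and by Theorem \ref{main} only case (c) needs attention. There the center leaves are lines, so every compact center arc lies in a plaque of a foliated box. The UBD property gives $\mu_x([-R,R])\ge K^{-2}R\,\mu_x([-1,1])$ for almost every $x$ and all $R\geq1$. Hence the limit \eqref{rate} is $1$, and Theorem \ref{growth} applies.
\end{proof}

\begin{rem}
Theorem \ref{main} does not describe the disintegration of volume when absolute continuity fails. Near the time-one map of a geodesic flow it is then atomic \cite{AVW1}, whereas for derived from Anosov maps it can be singular without atoms \cite{V1}. We do not know whether it is always atomic when $\pi_1(M)$ is not virtually solvable. To adapt the argument above, one would need a replacement for Lemma \ref{invariance} when the leafwise measures are singular and the center exponent is not zero.
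\end{rem}

\begin{thebibliography}{99}
\small
\bibitem{At} G. Atkinson, Recurrence of co-cycles and random walks, \emph{J. London Math. Soc.} 13 (1976).
\bibitem{AVW1} A. Avila, M. Viana, A. Wilkinson, Absolute continuity, Lyapunov exponents and rigidity I: geodesic flows, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{AVW2} A. Avila, M. Viana, A. Wilkinson, Absolute continuity, Lyapunov exponents, and rigidity II: systems with compact center leaves, \emph{Ergodic Theory Dynam. Systems} 42 (2022).
\bibitem{BP} L. Barreira, Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge University Press, 2007.
\bibitem{BFP} T. Barthelm\'e, S. Fenley, R. Potrie, Collapsed Anosov flows and self orbit equivalences, \emph{Comment. Math. Helv.} 98 (2023).
\bibitem{BGP} C. Bonatti, A. Gogolev, R. Potrie, Anomalous partially hyperbolic diffeomorphisms II: stably ergodic examples, \emph{Invent. Math.} 206 (2016).
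\bibitem{BZ} C. Bonatti, J. Zhang, Transitive partially hyperbolic diffeomorphisms with one-dimensional neutral center, arXiv:1904.05295.
\bibitem{BI} D. Burago, S. Ivanov, Partially hyperbolic diffeomorphisms of 3-manifolds with abelian fundamental groups, \emph{J. Mod. Dyn.} 2 (2008).
\bibitem{BSYY} J. Buzzi, Y. Shi, F. Yang, J. Yang, Margulis measures on expanding foliations: construction and rigidity, arXiv:2607.13556.
\bibitem{CP} S. Crovisier, M. Poletti, Invariance principle and non-compact center foliations, preprint (2022).
\bibitem{DG} J. DeWitt, A. Gogolev, Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms, \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem{EL} M. Einsiedler, E. Lindenstrauss, Diagonal actions on locally homogeneous spaces, \emph{Clay Math. Proc.} 10 (2010).
\bibitem{FP} S. Fenley, R. Potrie, Partially hyperbolic diffeomorphisms, ergodicity, and transverse foliations in dimension 3, arXiv:2510.15176.
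\bibitem{GS} S. Gan, Y. Shi, Rigidity of center Lyapunov exponents and $su$-integrability, \emph{Comment. Math. Helv.} 95 (2020).
\bibitem{Go} A. Gogolev, How typical are pathological foliations in partially hyperbolic dynamics: an example, \emph{Israel J. Math.} 187 (2012).
\bibitem{HP} A. Hammerlindl, R. Potrie, Pointwise partial hyperbolicity in three-dimensional nilmanifolds, \emph{J. London Math. Soc.} 89 (2014).
\bibitem{HP2} A. Hammerlindl, R. Potrie, Partial hyperbolicity and classification: a survey, \emph{Ergodic Theory Dynam. Systems} 38 (2018).
\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{Jo} J.-L. Journ\'e, A regularity lemma for functions of several variables, \emph{Rev. Mat. Iberoamericana} 4 (1988).
\bibitem{KSW} B. Kalinin, V. Sadovskaya, Z. J. Wang, Global smooth rigidity for toral automorphisms, arXiv:2407.13877.
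\bibitem{Le} F. Ledrappier, Propri\'et\'es ergodiques des mesures de Sina\"{\i}, \emph{Publ. Math. IH\'ES} 59 (1984).
\bibitem{Le2} F. Ledrappier, Positivity of the exponent for stationary sequences of matrices, in \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, 1986.
\bibitem{Mi} F. Micena, New derived from Anosov diffeomorphisms with pathological center foliation, arXiv:1505.02662.
\bibitem{MT} F. Micena, A. Tahzibi, Regularity of foliations and Lyapunov exponents of partially hyperbolic dynamics on 3-torus, \emph{Nonlinearity} 26 (2013).
\bibitem{MT2} F. Micena, A. Tahzibi, A note on rigidity of Anosov diffeomorphisms of the three torus, arXiv:1805.12288.
\bibitem{Po} R. Potrie, Partial hyperbolicity and foliations in $\T^3$, \emph{J. Mod. Dyn.} 9 (2015).
\bibitem{PSW} C. Pugh, M. Shub, A. Wilkinson, H\"older foliations, \emph{Duke Math. J.} 86 (1997).
\bibitem{SY} R. Saghin, J. Yang, Lyapunov exponents and rigidity of Anosov automorphisms and skew products, \emph{Adv. Math.} 355 (2019).
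\bibitem{SW} M. Shub, A. Wilkinson, Pathological foliations and removable zero exponents, \emph{Invent. Math.} 139 (2000).
\bibitem{TY} A. Tahzibi, J. Yang, Invariance principle and rigidity of high entropy measures, \emph{Trans. Amer. Math. Soc.} 371 (2019).
\bibitem{V1} R. Var\~ao, Center foliation: absolute continuity, disintegration and rigidity, \emph{Ergodic Theory Dynam. Systems} 36 (2016).
\bibitem{V2} R. Var\~ao, Rigidity for partially hyperbolic diffeomorphisms, arXiv:1608.05589.
\end{thebibliography}

\end{document}
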